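\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbf{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\lin}{\mathrm{lin}}

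\begin{document}
\title[Wandering Solitons of Chern-Simons-Schr\"odinger]{Wandering Solitons and Bubble Towers in the Energy Space of the Self-Dual Chern-Simons-Schr\"odinger System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the self-dual Chern-Simons-Schr\"odinger system in the energy space, without symmetry.
We show that every continuous path of finite-variance Jackiw-Pi solitons of a given mass
is followed for all time, to any prescribed accuracy, by a global $H^1$ solution.
As a consequence, soliton resolution with fixed profiles fails for this system.
There are also global solutions which form bubble towers of any height, although such towers were expected not to exist.
Along the way we prove the geodesic approximation for low-energy solutions.
The method is to steer the soliton with fast wave packets of very small mass, which act on it through an X-ray transform.
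\end{abstract}

\maketitle

\section{Introduction}

The Chern-Simons-Schr\"odinger system of Jackiw and Pi \cite{JP} couples a planar Schr\"odinger field $\phi$
to a gauge potential $A$ that $\phi$ itself generates.
Let $\D_\alpha:=\partial_\alpha+\ii A_\alpha$, and let $\varepsilon_{ij}$ be antisymmetric with $\varepsilon_{12}=1$.
With summation over $j=1,2$, the equations are
\begin{equation}\label{CSS}
\left\{\begin{aligned}
\D_t\phi-\ii\D_j\D_j\phi&=-\ii\kappa|\phi|^2\phi\;,\\
\partial_1A_2-\partial_2A_1&=-\tfrac12|\phi|^2\;,\\
\partial_tA_i-\partial_iA_0&=-\varepsilon_{ij}\im(\overline\phi\,\D_j\phi)\;.
\end{aligned}\right.
\end{equation}
We take the {\em self-dual} coupling $\kappa=-1$ and impose the Coulomb gauge $\partial_jA_j=0$, so that $\phi$ determines $A$.
The flow conserves the mass $\int|\phi|^2$ and the energy. At this coupling the energy is a perfect square:
\[
\int\Big(\frac12|\D_x\phi|^2-\frac14|\phi|^4\Big)\,\dd x=\frac12\int|\D_+\phi|^2\,\dd x\;,\qquad \D_\pm:=\D_1\pm\ii\D_2\;.
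\]
The states of zero energy are static solutions, the Jackiw-Pi solitons. They are parametrised by rational maps \cite{JP,ALN}.

The Cauchy problem is well understood in the energy space.
After work of Berg\'e-de\,Bouard-Saut \cite{BBS} and Huh \cite{Huh}, Lim \cite{Lim} proved local well-posedness in $H^1$ for data of any size,
and global well-posedness when $\kappa>0$ or the mass is small.
For small data, Liu-Smith-Tataru \cite{LST} proved local well-posedness in $H^s$, $s>0$, and Oh-Pusateri \cite{OP} proved scattering in weighted spaces.
This article is about the next question: what do large $H^1$ solutions do as $t\to\infty$ when solitons are present?

The available answers assume equivariance, $\phi=u(t,r)\ee^{\ii m\theta}$.
In that class Liu-Smith \cite{LS} proved scattering below the soliton mass, and blow-up solutions were constructed by Kim-Kwon \cite{KK} and Kim-Kwon-Oh \cite{KKO1}.
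Kim-Kwon-Oh \cite{KKO2} then proved soliton resolution for equivariant data of finite energy and variance:
the solution splits into radiation and at most one modulated copy of a fixed soliton.
They stated the expectation that bubble trees, meaning multi-solitons separated only by their scales,
do not exist even without symmetry \cite[Remark 1.3]{KKO2}.

We show that the general picture in the energy space is as far from this as it could be.
The soliton part of a global solution can follow an arbitrary path of finite-variance solitons.

Non-convergent bubbles are known for other equations.
Gustafson-Nakanishi-Tsai \cite{GNT} used slowly decaying data to make the scale of a harmonic map heat flow oscillate.
Topping \cite{Top} and Engelstein-Mendelson \cite{EM} obtained non-unique bubbles for specially built target manifolds.
The closest results are the recent counterexamples of Chen-Holmer-Shen \cite{CHS1,CHS2,CHS3} to fixed-profile resolution for energy-critical wave equations,
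in which the profile oscillates in a family of stationary states.
The same question is studied for the energy-critical Schr\"odinger equation in \cite{Shape}.
To our knowledge no result of this kind, and no bubble tower, was known for (\ref{CSS}).

\subsection{Statement of Results}
We identify $x\in\mathbb R^2$ with $z=x_1+\ii x_2$.
For $n\ge1$ let $\cR_n\subset\mathbb C^{2n}$ be the set of pairs $q=(P,R)$ of coprime polynomials with $R$ monic of degree $n$ and $\deg P<n$. Put
\[
S_q:=|P|^2+|R|^2\;,\qquad Q_q:=\sqrt8\,\frac{P'R-PR'}{S_q}\;.
\]
The $Q_q$ are the solitons of mass $8\pi n$.
Let $\cR_n^c$ be the set of $q\in\cR_n$ for which the coefficient of $z^{n-1}$ in $P$ equals $c$.
For $n\ge2$, the set $\cM_n:=\cR_n^0$ consists of the solitons with $xQ_q\in L^2$.
It is a connected complex manifold of dimension $2n-1$.

\begin{theorem}[Main Theorem]\label{Main}
Let $n\ge2$. Let $\gamma:[0,\infty)\to\cM_n$ be continuous and let $\delta:[0,\infty)\to(0,1]$ be non-increasing.
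Then there are a solution $\phi\in C([0,\infty),H^1)$ of (\ref{CSS}), an increasing homeomorphism $\alpha$ of $[0,\infty)$,
and a real function $\theta$ with $\theta(0)=0$, such that
\[
w(t):=\phi(t)-\ee^{\ii\theta(t)}Q_{\gamma(\alpha(t))}
\]
satisfies, for all $t\ge0$,
\begin{equation}\label{MainEst}
\|w(t)\|_{H^1}\le\delta(0)\;,\qquad \|w(t)\|_{H^1(|x|<t)}+\|w(t)\|_{L^4}\le\delta(\alpha(t))\;.
\end{equation}
\end{theorem}

The path may leave every compact set, and $\delta$ may tend to zero as fast as one likes.

We say that a global solution {\em resolves into solitons} if, as $t\to\infty$,
\begin{equation}\label{Resol}
\phi(t,z)-\sum_{j=1}^N\frac{\ee^{\ii\vartheta_j(t,z)}}{|\lambda_j(t)|}\,Q^j\Big(\frac{z-z_j(t)}{\lambda_j(t)}\Big)\to0\quad\text{in }L^2_{\mathrm{loc}}\;.
\end{equation}
Here $Q^1,\dots,Q^N\in L^2$ are fixed, the $\vartheta_j$ are arbitrary real functions, and $\lambda_j\in\mathbb C\setminus\{0\}$, $z_j\in\mathbb C$ satisfy
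$|\lambda_i/\lambda_j|+|\lambda_j/\lambda_i|+|z_i-z_j|/|\lambda_i|\to\infty$ for $i\ne j$.
Free waves tend to zero in $L^2_{\mathrm{loc}}$, and the $\vartheta_j$ absorb all gauge, Galilean and pseudoconformal phases.
So (\ref{Resol}) follows from any decomposition into radiation and decoupled solitons with fixed profiles.

\begin{corollary}\label{Cor}
\begin{enumerate}[(i)]
\item {\rm(Failure of soliton resolution)} Let $n\ge2$ and $q\in\cM_n$.
Every $H^1$ neighbourhood of $Q_q$ contains the initial datum of a global solution with the following property.
For every $q'\in\cM_n$ there are times $t_m\to\infty$ with $|\phi(t_m)|\to|Q_{q'}|$ in $L^2_{\mathrm{loc}}$.
This solution does not resolve into solitons.
\item {\rm(Bubble towers)} For every $N\ge1$ there are a global $H^1$ solution and scales $\lambda_j(t)>0$,
with $\lambda_1\to0$ and $\lambda_{j+1}/\lambda_j\to0$ as $t\to\infty$, such that
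\[
\Big\|\,|\phi(t)|^2-\sum_{j=1}^N\frac{32\lambda_j(t)^4|x|^2}{(\lambda_j(t)^4+|x|^4)^2}\Big\|_{L^1(|x|<t)}\to0\;.
\]
\end{enumerate}
\end{corollary}

Each term of the sum in (ii) is the density of the $1$-equivariant vortex at scale $\lambda_j$.
Thus the solution blows up in infinite time through a concentric tower.
One can also make a vortex split into two distant solitons and recombine infinitely often,
by taking $P/R=1/(z^2-a)$ with $a$ oscillating between $0$ and larger and larger values.

\begin{remark}
The solutions above are not equivariant, and we do not claim that they have finite variance or more than $H^1$ regularity.
We show that $w$ disperses in the sense of (\ref{MainEst}), not that it converges to a free wave.
Our results do not exclude a weaker form of resolution in which the profiles depend on time.
\end{remark}

The proof needs a description of slow motion, which is of independent interest.
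Let $\cK_q:=\{p/S_q:\ p\text{ a polynomial},\ \deg p\le2n-2\}$, and let $\Pi_q$ be the orthogonal projection of $L^2$ onto $\cK_q$.
The map
\[
\xi_q(\dot q):=-\ii\sqrt2\,(\dot PR-P\dot R)/S_q
\]
is an isomorphism from $T_q\cR_n^c$ onto $\cK_q$. We give $\cR_n^c$ the metric
\[
\|\xi_q(\dot q)\|_{L^2}^2=2\int\frac{|\dot f|^2}{(1+|f|^2)^2}\,\dd x\;,\qquad f=P/R\;.
\]
This is the metric introduced by Ward \cite{Ward} for lumps in the $\mathbb{CP}^1$ model.

\begin{theorem}[Geodesic approximation]\label{Geo}
Let $n\ge1$ and let $q:[0,1]\to\cR_n^c$ be a geodesic. Let $\phi^\epsilon(0)\in H^1$ satisfy, as $\epsilon\to0$,
\[
\|\phi^\epsilon(0)-Q_{q(0)}\|_{L^2}\to0\;,\quad \|\D_+\phi^\epsilon(0)\|_{L^2}=O(\epsilon)\;,\quad
\epsilon^{-1}\Pi_{q(0)}\D_+\phi^\epsilon(0)\to\xi_{q(0)}(\dot q(0))\;.
\]
Then for small $\epsilon$ the solution exists on $[0,1/\epsilon]$, and
$\sup_{0\le t\le1/\epsilon}\|\phi^\epsilon(t)-Q_{q(\epsilon t)}\|_{H^1}\to0$.
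\end{theorem}

The data need not be well prepared: radiation may carry a fixed fraction of the energy.
The geodesic approximation goes back to Manton \cite{Man}. Rigorous versions for relativistic models are due to Stuart \cite{Stu} and Speight \cite{Spe}, among others.

\subsection{Overview of the proof}
We use two exact structures. First, $\psi:=\D_+\phi$ solves the same linear equation as $\phi$.
In the equivariant case this is the conjugation identity of \cite{KK,KKO1}.
Second, the kernel of $\D_+$ is explicit for every $\phi$, by the observation of Aharonov-Casher \cite{AC}.
The components of $\psi$ along this kernel change at a rate that is quadratic in $\psi$.
In Section \ref{S3} we combine this with an averaging argument of RAGE type to obtain the geodesic law. No modulation analysis is needed.

To change the velocity of a soliton, we send through it wave packets of frequency $K\gg1$ and mass of order $\epsilon=K^{-7}$.
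They are small in $H^1$. A packet carries magnetic flux, and so it imprints on the soliton a phase of order $\epsilon$.
The resulting change of velocity is an X-ray transform, as in high-velocity scattering theory \cite{EW,BW}.
Since this transform is injective, finitely many packets can produce any velocity, up to rotation of the constant phase.

We approximate $\gamma$ by a broken geodesic and run through its pieces at speeds $\epsilon_1\gg\epsilon_2\gg\cdots$.
As in Merle \cite{Mer}, the solution is built backwards in time and obtained by compactness.
The main difficulty is that the packets of the earlier pieces are still present during the later ones,
and their energy is far larger than that of the slow motion.
In Section \ref{S4} we attach the packets to the solution by gauge phases that depend on the solution itself.
This separates them from the soliton with an error that is integrable in time.
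Section \ref{S5} treats one piece of the broken geodesic, and Section \ref{S6} joins the pieces.

\section{Notations and Preliminaries}

We write $\|\cdot\|_p$ for the $L^p(\mathbb R^2)$ norm, $\|\cdot\|=\|\cdot\|_2$, and $\langle f,g\rangle=\int f\overline g$.
We fix a radial cutoff $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and supported in $|x|<2$.
Vectors are also viewed as complex numbers, and $k\cdot x$ is the real inner product.
Let $\partial_\pm:=\partial_1\pm\ii\partial_2$, and let $\cC f:=\frac1{2\pi z}*f$, so that $\partial_+\cC f=f$. We use the standard bounds
\begin{equation}\label{Cauchy}
\|\cC f\|_4\lesssim\|f\|_{4/3}\;,\qquad\|\cC f\|_\infty\lesssim\|f\|_{3/2}+\|f\|_3\;,\qquad\|\cC\partial_\pm f\|=\|f\|\;.
\end{equation}
A function is called {\em smooth} if it lies in every $H^s$, and depends smoothly on time when time is present.

\begin{theorem}[Lim \cite{Lim}, Huh \cite{Huh}]\label{LWP}
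Every datum in $H^1$ has a maximal solution in $C_tH^1$, which depends continuously on the datum.
The solution is smooth if the datum is smooth, and it can be continued as long as its $H^1$ norm stays bounded.
It is the only solution in $L^\infty_tH^1$ with that datum.
\end{theorem}

\subsection{The self-dual structure}
Given $\phi$, put $\rho:=|\phi|^2$. Define the real function $U$ by $\partial_-U=\frac12\cC\rho$ and $\int_{|x|<1}U=0$.
Then $\triangle U=\rho/2$, and in the Coulomb gauge $A_1+\ii A_2=-\ii\partial_+U$. Hence
\begin{equation}\label{Dpm}
\D_\pm=\partial_\pm\pm\partial_\pm U\;,\qquad \D_+^*=-\D_-\;,\qquad \D_-\D_+=\D_j\D_j+\tfrac12\rho=\D_+\D_-+\rho\;.
\end{equation}
In particular
\begin{equation}\label{Bog}
\|\D_xf\|^2=\|\D_+f\|^2+\tfrac12\int\rho|f|^2\;.
\end{equation}
Put $\psi:=\D_+\phi$ and $J:=\overline\phi\psi$.
The last equation of (\ref{CSS}) reads $\partial_t(A_1+\ii A_2)-\partial_+(A_0-\rho/2)=J$, which gives $A_0-\rho/2=-\re\cC J$.
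So (\ref{CSS}) is the equation $\cL\phi=0$, where $\cL=\cL_\phi:=\cL[\rho,J]$ and
\[
\cL[\varrho,\jmath]:=\partial_t-\ii\re\cC\jmath-\ii\big(\partial_--\tfrac12\cC\varrho\big)\big(\partial_++\tfrac12\overline{\cC\varrho}\big)\;.
\]
We also set
\[
\cB\jmath:=-\cC\jmath+\frac{\ii}{\pi}\int_{|x|<1}\im\cC\jmath\,\dd x\;.
\]

\begin{lemma}\label{Ident}
Let $\phi$ be smooth.
\begin{enumerate}[(i)]
\item We have $\frac{\dd}{\dd t}\langle f,g\rangle=\langle\cL f,g\rangle+\langle f,\cL g\rangle$. For a bounded Lipschitz weight $w(x)\ge0$,
\begin{equation}\label{Weight}
\Big|\frac{\dd}{\dd t}\|wf\|\Big|\le2\|\nabla w\|_\infty\|\D_+f\|+\|w\|_\infty\|\cL f\|\;.
\end{equation}
\item If $E=\cL\phi$, then $\cL\psi=\D_+E+\overline{\cC\re(\overline\phi E)}\,\phi$.
\item If $\phi$ is a solution, then $\cL\psi=0$ and $\partial_tU=\im\cB J$. For every polynomial $p$,
\begin{equation}\label{Kernel}
\cL(p\ee^{-U})=\ii(\cB J)\,p\ee^{-U}\;.
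\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $\cL-\partial_t$ is skew-adjoint, and
\begin{equation}\label{Cont}
\partial_t|f|^2=-2\im\partial_-(\overline f\,\D_+f)+2\re(\overline f\cL f)\;.
\end{equation}
This gives (i). Taking $f=\phi$ in (\ref{Cont}) gives $\partial_t\partial_+U=-\partial_+\im\cC J+\overline{\cC\re(\overline\phi E)}$.
Together with (\ref{Dpm}) this yields $[\cL,\D_+]=\ii J-\ii\rho\D_++\overline{\cC\re(\overline\phi E)}$.
The first two terms cancel when applied to $\phi$, which proves (ii).
If $E=0$, the normalisation of $U$ gives $\partial_tU=\im\cB J$. Then (\ref{Kernel}) follows from $\D_+(p\ee^{-U})=0$.
\end{proof}

\subsection{The solitons}
For $\phi=Q_q$ we have $U=\log S_q+\text{const}$. We write $\D^Q_\pm$ for the corresponding operators.
The kernel of $\D_+^Q$ in $L^2$ is $\cK_q$. If $q\in\cM_n$, then $Q_q$ and all its derivatives are $O(\jx^{-3})$.

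\begin{lemma}\label{Moduli}
\begin{enumerate}[(i)]
\item The $Q_q$, $q\in\cR_n$, are exactly the $\phi\in H^1$ with $\D_+\phi=0$ and $\|\phi\|^2=8\pi n$.
\item The map $q\mapsto Q_q$ is an injective immersion. Its inverse is continuous for the $L^2$ topology on bounded subsets of $H^1$.
The density $|Q_q|^2$ determines $q$ up to $P\mapsto\ee^{\ii\theta}P$, and its derivative vanishes only in the direction $(\ii P,0)$.
\item Along a path $q(\tau)$ in $\cR_n^c$, with $Q=Q_q$ and $\xi=\xi_q(\dot q)$,
\begin{equation}\label{Tangent}
\partial_\tau Q=\ii\D^Q_-\xi+\ii\re\cC(\overline Q\xi)\,Q\;,\qquad\partial_\tau|Q|^2=-2\im\partial_-(\overline Q\xi)\;.
\end{equation}
\item The path is a geodesic if and only if, for each fixed polynomial $p_0$ of degree at most $2n-2$,
\begin{equation}\label{GeoEq}
\frac{\dd}{\dd\tau}\langle\xi,p_0\ee^{-U}\rangle=\langle\xi,\ii\cB(\overline Q\xi)\,p_0\ee^{-U}\rangle\;.
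\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is \cite[Theorem 2]{ALN}, after complex conjugation and a change of normalisation.
That theorem gives the pair $(P,R)$ up to $\mathbb R_+\times SU(2)$, and we use this freedom to make $R$ monic and $\deg P<n$.

For (ii), $|Q_q|^2$ determines $\nabla\log S_q$, hence the polynomial $S_q$, whose leading term is $|z|^{2n}$.
The coefficient of $\overline z^{\,n}$ in $S_q$ is $R$. So $|P|^2$ is determined as well.
Next, $Q_q$ determines $P'R-PR'$, and $P\mapsto P'R-PR'$ is injective on polynomials of degree less than $n$.
Each of these steps is continuous; for the first we use (\ref{Cauchy}).
If the derivative of $|Q_q|^2$ vanishes, then $\dot S/S$ is harmonic and tends to zero at infinity.
So $\dot S=0$, $\dot R=0$ and $\dot P\in\ii\mathbb RP$. In that direction $\dot Q$ is the same multiple of $Q$, so the map is an immersion.

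Put $v=P'R-PR'$, $p=\dot PR-P\dot R$ and $\beta=(\dot P\overline P+\dot R\overline R)/S$. Expanding both sides gives
\[
\partial_{\overline z}\beta=p\overline v/S^2\;,\qquad\dot v-2\beta v=p'-2p\,\partial_zS/S\;,\qquad\dot S/S=2\re\beta\;.
\]
The first identity says $\cC(\overline Q\xi)=-2\ii\beta$. The other two then give (\ref{Tangent}).
They also show that (\ref{GeoEq}) is equivalent to $\int(\dot p-2\beta p)\overline{p_0}\,S^{-2}=0$.
Now $(\dot p-2\beta p)/R^2=\ddot f-2\overline f\dot f^2/(1+|f|^2)$ is the covariant acceleration of $f=P/R$ in the round sphere,
and $p_0/R^2$ ranges over the tangent space. This is the geodesic equation.
\end{proof}

From now on $n$ is fixed and $c_0:=1/(100n)$.

\begin{lemma}\label{Near}
Let $q$ range over a compact subset of $\cR_n$. There are $c,C>0$ with the following property.
If $\phi=u+W\in H^1$, $\|\psi\|\le1$, $\|W\|_{H^1}\le c_0$ and $\|u-Q_q\|\le c$, then
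\begin{equation}\label{NearEst}
\|\phi\|_{H^1}\le C\;,\qquad\ee^{-U}\le C\jx^{-2n+1/4}\;.
\end{equation}
If also $\|u-Q_q\|+\|W\|_\infty\to0$ along a sequence, then $\rho-|Q_q|^2\to0$ in $L^{3/2}\cap L^3$,
$\nabla U-\nabla\log S_q\to0$ uniformly, and $\|u-Q_q\|_{H^1}\lesssim\|\D_+u\|+o(1)$.
\end{lemma}
\begin{proof}
By (\ref{Bog}) and (\ref{Cauchy}), $\|\nabla\phi\|\lesssim1+\|\phi\|_4^2\lesssim1+\|u-Q_q\|\,\|\phi\|_{H^1}$. This gives the first bound for small $c$.

Up to a bounded constant, $4\pi U(x)=\int\log(|x-y|/\langle y\rangle)\rho(y)\,\dd y$.
Replacing $|x-y|$ by $\langle x-y\rangle$ changes the integral by $O(\|\rho\|)$.
The new kernel is at least $-\log\jx-C$ for all $y$, and at least $\log\jx-C_L$ for $|y|\le L$.
For suitable $L$ and $c$, the mass of $\phi$ in $|y|\le L$ is at least $8\pi n-1$, and the mass outside is at most $1$.
This gives the second bound.

The last statements follow from interpolation, from (\ref{Cauchy}), and from the identity
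$\partial_+(u-Q_q)=\D_+u-u\,\partial_+U+Q_q\partial_+\log S_q$.
\end{proof}

\section{Slow Solutions}\label{S3}

In this section $\phi$ is a smooth solution on a compact interval $I$, with a smooth splitting
\begin{equation}\label{Split}
\phi=u+W\;,\qquad\psi=\zeta+\Psi\;,\qquad\|W\|_{H^1}\le c_0\;,\qquad\|\psi\|\le1\;.
\end{equation}
Later $(W,\Psi)$ will be the radiation. For Theorem \ref{Geo} it is zero.

\begin{proposition}\label{Slow}
Let $q:[0,1]\to\cR_n^c$ be a geodesic. Let $\epsilon\to0$ along a sequence.
For each $\epsilon$, let $\phi$ be as in (\ref{Split}) on an interval $I\subset[0,1/\epsilon]$ with an endpoint $t_*$, where $\epsilon t_*\to\tau_*$. Assume:
\begin{enumerate}[(a)]
\item $\|u(t_*)-Q_{q(\tau_*)}\|\to0$ and $\epsilon^{-1}\Pi_{q(\tau_*)}\zeta(t_*)\to\xi_{q(\tau_*)}(\dot q(\tau_*))$;
\item $\sup_I\|\zeta\|=O(\epsilon)$ and $\sup_I\|W\|_\infty\to0$;
\item $\int_I\big(\|\cL u\|+\|\D_+u-\zeta\|+\|\jx^{-7/4}\cB(J-\overline u\zeta)\|+\epsilon^{-1}\|\jx^{-1/2}\cL\zeta\|\big)\,\dd t\to0$.
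\end{enumerate}
Then $\sup_I\|u(t)-Q_{q(\epsilon t)}\|\to0$.
\end{proposition}
\begin{proof}
By continuity we may assume that $\|u-Q_{q(\epsilon t)}\|\le c$ on $I$, so that (\ref{NearEst}) holds.
We use the time $\tau=\epsilon t$, put $\hat\zeta:=\zeta/\epsilon$, and pass to subsequences freely.
In particular $\epsilon I$ converges to an interval.

{\em Step 1: compactness.}
For a test function $f(x)$, Lemma \ref{Ident}(i) gives
\begin{equation}\label{ueq}
\frac{\dd}{\dd\tau}\langle u,f\rangle=-\ii\langle\hat\zeta,\D_+f\rangle-\ii\langle u,\re\cB(\overline u\hat\zeta)f\rangle+\text{error}\;.
\end{equation}
By (c), the error tends to zero in $L^1_\tau$. The other terms are bounded.
By (\ref{Weight}), the $L^2$ norm of $u$ on $|x|\ge2L$ is $O(1/L)+o(1)$, and $\|u\|^2\to8\pi n$.
Hence $u$ converges in $L^2$, uniformly in $\tau$, to a continuous path that is bounded in $H^1$.
If the limit interval is a point, we are done.
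Otherwise $\D_+u\to0$ in $L^1_\tau L^2$, and by Lemma \ref{Moduli} the limit is $Q=Q_{\tilde q(\tau)}$ with $\tilde q$ continuous.

Let $\deg p\le2n-2$. By (\ref{NearEst}), $|p\ee^{-U}|\lesssim\jx^{-7/4}$.
By Lemma \ref{Near}, $p\ee^{-U}$ converges in $L^2\cap L^4$, uniformly in $\tau$, to the corresponding function for $Q$.
By (\ref{Kernel}) and (c),
\begin{equation}\label{pieq}
\frac{\dd}{\dd\tau}\langle\hat\zeta,p\ee^{-U}\rangle=\langle\hat\zeta,\ii\cB(\overline u\hat\zeta)\,p\ee^{-U}\rangle+\text{error}\;,
\end{equation}
and again the error tends to zero in $L^1_\tau$. The first term on the right is bounded by (\ref{Cauchy}).
So $\Pi_{\tilde q}\hat\zeta$ converges uniformly to a continuous $\xi(\tau)\in\cK_{\tilde q(\tau)}$.

{\em Step 2: the rest of $\hat\zeta$ averages out.}
Let $G(\tau)\ge0$ be a weak limit, in $L^2_\tau$ with values in the Hilbert-Schmidt class, of the operators $\langle\cdot,\hat\zeta\rangle\hat\zeta$.
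Let $H(\tau):=-\D^Q_-\D^Q_+$.
For test functions $f,g$, differentiate $\langle\hat\zeta,f\rangle\langle g,\hat\zeta\rangle$ in $t$ by Lemma \ref{Ident}(i),
and integrate in $\tau$ against a test function.
Since $\partial_t=\epsilon\partial_\tau$, the left side tends to zero.
On the right only the terms containing $\D_-\D_+$ survive, and $-\D_-\D_+f\to Hf$ in $L^2$ by Lemma \ref{Near}.
We obtain $\langle Gg,Hf\rangle=\langle GHg,f\rangle$ for almost every $\tau$.

Test functions form a core for $H$, so $G$ commutes with the resolvent of $H$.
The eigenspaces of $G$ with non-zero eigenvalue are finite-dimensional. They are therefore spanned by eigenfunctions of $H$.
Now $H=-\D_j\D_j-\frac12|Q|^2$ is non-negative, and its magnetic field and potential are bounded and $o(1/|x|)$.
Such an operator has no positive eigenvalues \cite[Theorem 1.3]{AHK}.
Hence the range of $G$ lies in $\ker H=\cK_{\tilde q}$.
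This means that $\langle\hat\zeta-\xi,f\rangle\to0$ strongly in $L^2_\tau$ for every $f\in L^2$.

{\em Step 3: the limit.}
The real-linear map $h\mapsto\cB(\overline Qh)\,p/S_{\tilde q}$ is compact on $L^2$ and depends continuously on $\tau$.
By Step 2 we may replace $\hat\zeta$ by $\xi$ in the limits of (\ref{ueq}) and (\ref{pieq}).
The first limit is (\ref{Tangent}). Since $q\mapsto Q_q$ is an immersion, $\tilde q$ is a $C^1$ path in $\cR_n^c$ with $\xi_{\tilde q}(\dot{\tilde q})=\xi$.
The second limit is (\ref{GeoEq}). So $\tilde q$ is a geodesic, and $\tilde q=q$ by (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Geo}]
By continuous dependence it is enough to treat smooth data.
Apply Proposition \ref{Slow} with $W=\Psi=0$ on any compact interval $[0,t]\subset[0,1/\epsilon]$ on which the solution exists.
Condition (b) is conservation of energy, and the integrand in (c) vanishes.
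Lemma \ref{Near} gives convergence in $H^1$, and Theorem \ref{LWP} then gives existence up to time $1/\epsilon$.
\end{proof}

We also need a quantitative statement for a soliton that is almost at rest.

\begin{lemma}\label{Rest}
Let $q\in\cM_n$, and let $\phi$ be as in (\ref{Split}) on $I=[t_1,t_2]$. Put $d:=\|u(t_2)-Q_q\|+\|W(t_2)\|_\infty$ and
\[
N:=\int_I\big(\|\zeta\|+\|\cL u\|+\|\jx^{-9/4}\cB(J-\overline u\zeta)\|\big)\,\dd t\;.
\]
If $d$ and $N$ are small, then $\sup_I\|u-Q_q\|\le CN+\varpi(d)$.
Here the smallness, $C$ and $\varpi$ depend only on $q$, and $\varpi(d)\to0$ as $d\to0$.
\end{lemma}
\begin{proof}
Choose the polynomial $p$, of degree at most $2n-3$, so that $\xi:=p\ee^{-U}$ equals $Q_q$ when $\phi=Q_q$.
As long as $\|u-Q_q\|\le c$ we have $|\xi|\lesssim\jx^{-11/4}$.
Lemma \ref{Near} and dominated convergence give $\|\xi(t_2)-Q_q\|\to0$ as $d\to0$.
By Lemma \ref{Ident}(iii) and (\ref{Cauchy}),
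\[
\|\cL\xi\|+\|\partial_t\xi\|\le2\|(\cB J)\xi\|\lesssim\|\zeta\|+\|\jx^{-9/4}\cB(J-\overline u\zeta)\|\;.
\]
So both $\|u-\xi\|$ and $\|\xi-Q_q\|$ change by $O(N)$. A continuity argument finishes the proof.
\end{proof}

\section{Wave Packets}\label{S4}

\subsection{Free packets}
A {\em packet} is specified by a number $K\ge10^5$, a unit vector $\omega$, a time $t_0\ge1$, a Schwartz function $Y$ called its profile, and a sign.
In this section, constants depend only on $n$ and on Schwartz seminorms of the profile. Put
\[
k:=K\omega\;,\quad t':=t-t_0\;,\quad s:=|t'|\;,\quad\ell:=K^{1/10}s\;,\quad B^r:=\{x:|x-2kt'|\le r\ell\}\;.
\]
An {\em outgoing} packet is defined for $t'\ge1$, and an {\em incoming} one for $t'\le-1$.
Write $\cL_\phi\phi=\partial_t\phi-\ii\triangle\phi-\cN(\phi)$, and define
\begin{gather*}
Z_0(y):=K^{-3.5}\chi(4y/K^{1/10})Y(y)\;,\qquad Z(\sigma):=\chi(2y/K^{1/10})\,\ee^{\ii\sigma\triangle}Z_0+\sigma\cN(Z_0)\;,\\
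V(t,x):=\frac1{t'}\ee^{\ii|x|^2/4t'}Z\Big(-\frac1{t'},\frac x{t'}-2k\Big)\;,\qquad V^1:=\big(\partial_++\tfrac12\overline{\cC|V|^2}\big)V\;.
\end{gather*}

\begin{lemma}\label{Free}
The functions $V,V^1$ are supported in $B^1$. For $f\in\{KV,V^1\}$ and $m=0,1$,
\begin{equation}\label{Vbd}
\|\nabla^mf\|+s\|\nabla^mf\|_\infty\lesssim K^{m-2.5}\;,\qquad\Big|\Big(\partial_--\frac{\ii\overline z}{2t'}\Big)f\Big|\lesssim K^{-2.5}s^{-2}\;.
\end{equation}
Moreover
\begin{gather}
\|\cL_VV\|+\|\cL_VV^1\|\lesssim K^{-9.5}s^{-3}\;,\label{Vres}\\
|\cC|V|^2|+|\cC(\overline VV^1)|\lesssim K^{-6}s^{-1}\;,\qquad|\cB(\overline VV^1)|\lesssim K^{-7}s^{-1}\min(\jx/s,K)\;.\label{Vpot}
\end{gather}
\end{lemma}
\begin{proof}
For $|\sigma|\le1$, the function $K^{3.5}Z(\sigma)$ is bounded in Schwartz space and supported in $|y|\le K^{1/10}$. This gives (\ref{Vbd}).

Let $\rho_Z,J_Z$ be the density and current of $Z$. The identity $\cC(z\varrho)=z\cC\varrho-\frac1{2\pi}\int\varrho$ gives
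\[
\cC|V|^2=\frac{\cC\rho_Z}{t'}\;,\qquad
\cC(\overline VV^1)=\frac{\ii z}{2t'^2}\cC\rho_Z-\frac{\ii}{4\pi t'}\int\rho_Z+\frac{\cC J_Z}{t'^2}\;,
\]
where the right sides are evaluated at $y=x/t'-2k$. We have $|\cC\rho_Z|+|\cC J_Z|\lesssim K^{-7}\langle y\rangle^{-1}$.
The purely imaginary constant does not contribute to $\cB$. This proves (\ref{Vpot}).

The same formulas give the pseudoconformal covariance $\cL_VV=t'^{-3}\ee^{\ii|x|^2/4t'}\cL_ZZ$. Here
\[
\cL_ZZ=\cN(Z_0)-\cN(Z)-\ii\sigma\triangle\cN(Z_0)-\ii[\triangle,\chi(2y/K^{1/10})]\ee^{\ii\sigma\triangle}Z_0\;.
\]
This is $O(K^{-10.5}|\sigma|)$ in Schwartz space.
Indeed $\cN$ is at least cubic, and the last term vanishes at $\sigma=0$ and is supported in $|y|\ge K^{1/10}/2$.
Now (\ref{Vres}) follows from Lemma \ref{Ident}(ii).
\end{proof}

\subsection{Attaching packets to a solution}
Let $\phi$ be a smooth solution with $\|\phi\|\le\sqrt{8\pi n}+2$. Put $\chi_B:=\chi((x-2kt')/2\ell)$.
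We define a real function $\Theta$ in the interior of $B^2$ by two conditions:
\begin{equation}\label{Theta}
\partial_+\Theta=\tfrac\ii2\overline{\cC((1-\chi_B)\rho)}\;,\qquad
h:=\partial_t\Theta-\re\cC((1-\chi_B)J)\quad\text{vanishes at }x=2kt'\;.
\end{equation}
The first equation is solvable because its right side is antiholomorphic there.
The two conditions determine $\Theta$ up to one real constant, which we may choose freely.
For $f$ supported in $B^1$ we have
\begin{equation}\label{Conj}
\D_+(\ee^{\ii\Theta}f)=\ee^{\ii\Theta}\big(\partial_++\tfrac12\overline{\cC(\chi_B\rho)}\big)f\;,\qquad
\cL(\ee^{\ii\Theta}f)=\ee^{\ii\Theta}\big(\cL[\chi_B\rho,\chi_BJ]+\ii h\big)f\;.
\end{equation}
Differentiating (\ref{Theta}) and using (\ref{Cont}), we find in $B^2$
\begin{equation}\label{heq}
\partial_+h=-\tfrac\ii2\overline{\cC\big(\rho\,\partial_t\chi_B+2\im(J\partial_-\chi_B)\big)}\;.
\end{equation}

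Now take finitely many packets, indexed by $j$, whose balls $B_j^{16}$ are pairwise disjoint. Put
\begin{gather*}
W_j:=\ee^{\ii\Theta_j}V_j\;,\quad\Psi_j:=\ee^{\ii\Theta_j}V_j^1\;,\quad W:=\sum_jW_j\;,\quad\Psi:=\sum_j\Psi_j\;,\quad u:=\phi-W\;,\quad\zeta:=\psi-\Psi\;,\\
\mu_j:=\|u\|_{L^2(B_j^8)}\;,\qquad r_j:=\|\cL W_j\|+\|\cL\Psi_j\|+\|\D_+W_j-\Psi_j\|\;.
\end{gather*}
Thus $\|\cL u\|+\|\cL\zeta\|+\|\D_+u-\zeta\|\le\sum_jr_j$.

\begin{lemma}\label{Err}
There is $c>0$ such that, if $\mu_j+\|\zeta\|\le c$, then
\begin{equation}\label{rj}
r_j\lesssim K_j^{-9.5}s_j^{-3}+K_j^{-4.9}s_j^{-1}\big(\|\zeta\|+\mu_j/s_j\big)+K_j^{-1.5}s_j^{-1}(\mu_j+\|\zeta\|)^2\log\ell_j\;.
\end{equation}
Moreover, for $b\in\{\frac12,1\}$,
\begin{equation}\label{Bj}
\|\jx^{-5/4-b}\cB(J-\overline u\zeta)\|\lesssim\sum_j\Big(K_j^{-6-b}s_j^{-1-b}+K_j^{-3.5}s_j^{-1}(\mu_j+\|\zeta\|)\Big)\;.
\end{equation}
\end{lemma}
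\begin{proof}
We drop the index $j$, and write $W,\Psi$ for the single packet. Put
\[
\varrho:=\chi_B\rho-|V|^2=2\re(\overline Wu)+\chi_B|u|^2\;,\qquad
\jmath:=\chi_BJ-\overline VV^1=\overline W\zeta+\overline u\Psi+\chi_B\overline u\zeta\;,
\]
and $\eta:=\|\D_+u\|_{L^2(B^8)}$.

{\em Local bounds for $u$.}
Let $\tilde\chi$ be a cutoff equal to $1$ on $B^4$ and supported in $B^8$. Apply (\ref{Bog}) to $\tilde\chi u$, using $\rho\le2|u|^2+2|W|^2$.
We have
\[
\int\tilde\chi^2|u|^4\lesssim\|\nabla(\tilde\chi|u|^2)\|_1^2\lesssim\mu^2\big(\|\nabla|\tilde\chi u|\|^2+\mu^2/\ell^2\big)\;.
\]
For small $\mu$, the diamagnetic inequality therefore gives $\|\nabla|\tilde\chi u|\|\lesssim\eta+\mu/s$.
Hence $\|u\|_{L^p(B^4)}\lesssim\mu+\eta$ for $2\le p\le6$.
By (\ref{Conj}) and (\ref{Cauchy}),
\[
\|\D_+W-\Psi\|\le\|\cC\varrho\|_4\|V\|_4\lesssim s^{-1/2}\mu\,(s^{-1/2}+\mu+\eta)\;.
\]
Consequently
\begin{equation}\label{eta}
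\eta\lesssim\|\zeta\|+\mu/s+\mu^2\;,\qquad\|\cC\varrho\|_\infty\lesssim\mu+\eta\;.
\end{equation}

{\em Reduction.}
On the support of $\nabla\chi_B$ we have $\phi=u$ and $\psi=\zeta$.
So (\ref{heq}) gives $|h|\lesssim\ell^{-1}(K\mu^2+\mu\|\zeta\|)$ on $B^1$.
By (\ref{Conj}), (\ref{eta}) and Lemma \ref{Free},
\[
r\lesssim K^{-9.5}s^{-3}+K^{-1.5}s^{-1}\big(X+(\mu+\|\zeta\|)^2\big)\;,\qquad
X:=\|\cC\varrho\|_{L^2(B^1)}+\|\cC\jmath\|_{L^2(B^1)}+\|\varrho\|\;.
\]
It remains to prove $X\lesssim K^{-3.4}(\|\zeta\|+\mu/s)+(\mu+\|\zeta\|)^2\log\ell$.
For $\|\varrho\|$ this is clear. For $f$ supported in $B^4$, Young's inequality gives
\begin{equation}\label{Young}
\|\cC f\|_{L^2(B^1)}\lesssim\ell\|f\|\;,\qquad\|\cC f\|_{L^2(B^1)}\lesssim\|f\|_1\log\ell+\|f\|_{4/3}\;.
\end{equation}
The first bound handles $\overline W\zeta$. The second handles $\chi_B|u|^2$ and $\chi_B\overline u\zeta$.

{\em The terms linear in $u$.}
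Here we use the oscillation of the packet. For $F\in\{W,\Psi\}$ put $\tilde F:=\frac{2t'}{\ii\overline z}F$ and $F^\flat:=\D_-\tilde F-F$.
On $B^1$ we have $|z|\approx Ks$. By (\ref{Vbd}), (\ref{Vpot}) and (\ref{eta}),
\[
|\tilde F|\lesssim K^{-3.5}s^{-1}\;,\qquad|F^\flat|\lesssim K^{-3.5}s^{-1}(s^{-1}+\mu+\eta)\;.
\]
Also
\[
\overline Fu=\partial_+\big(\overline{\tilde F}u\big)-\overline{\tilde F}\,\D_+u-\overline{F^\flat}u\;.
\]
Apply $\cC$ to this identity and to its conjugate. Use (\ref{Cauchy}) for the first term and (\ref{Young}) for the other two. We get
\[
\|\cC(\overline Fu)\|_{L^2(B^1)}+\|\cC(F\overline u)\|_{L^2(B^1)}\lesssim K^{-3.4}\big(\mu/s+\eta+\mu(\mu+\eta)\big)\;.
\]
With (\ref{eta}), this completes the proof of (\ref{rj}).

For (\ref{Bj}), each packet contributes $\overline VV^1+f$ to $J-\overline u\zeta$, where $f=\overline W\zeta+\overline u\Psi$.
The first term is covered by (\ref{Vpot}).
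The function $f$ is supported in $B^1$, and $\|f\|_1+\|f\|_{4/3}\lesssim K^{-2.5}(\mu+\|\zeta\|)$.
For $|x|\le Ks$ we use $|\cC f|\lesssim\|f\|_1/(Ks)$.
For $|x|\ge Ks$ we use (\ref{Cauchy}) and $\|\jx^{-7/4}\|_{L^4(|x|\ge Ks)}\lesssim(Ks)^{-5/4}$.
\end{proof}

We will integrate these bounds backwards from a time $T$. Put
\begin{equation}\label{mdef}
m(t):=\|\zeta(T)\|+\int_t^T\sum_jr_j\;,\qquad\lambda_j(t):=\|u(T)\|_{L^2(B_j^{16}(t))}+\frac1{s_j}\int_t^Tm\;.
\end{equation}

\begin{lemma}\label{Gron}
We have $\|\zeta\|\le m$ and $\mu_j\lesssim\lambda_j+m$.
If $\lambda_j+m\log\ell_j$ is small enough, then $r_j\le C_j(K_j^{-1.5}s_j^{-1}m+F_j)$, where
\[
F_j:=K_j^{-9.5}s_j^{-3}+K_j^{-4.9}\lambda_js_j^{-2}+K_j^{-1.5}\lambda_j^2s_j^{-1}\log\ell_j\;.
\]
The constant $C_j$ depends only on $n$ and on Schwartz seminorms of $Y_j$.
\end{lemma}
\begin{proof}
The first bound is (\ref{Weight}) with $w=1$.
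For the second, fix $t$. Apply (\ref{Weight}) on $[t,T]$ to $u$, with a cutoff equal to $1$ on $B_j^8(t)$ and supported in $B_j^{16}(t)$.
Now insert both bounds in (\ref{rj}).
\end{proof}

Since $|\nabla\Theta_j|\lesssim1$ on $B_j^1$, we may enlarge $C_j$ so that $\|W_j\|_{H^1}+\|\Psi_j\|\le C_jK_j^{-1.5}$.

\begin{definition}
Fix $\delta_0\in(0,c_0]$. A finite family of packets is {\em admissible} if $\sum_jC_jK_j^{-1.5}<\delta_0$,
and the sets of unit vectors within distance $K_j^{-1/2}$ of $\pm\omega_j$ are pairwise disjoint.
\end{definition}

For an admissible family the balls $B_j^{16}$ are disjoint, and $B_j^{16}\subset\{|x|\ge K_js_j\}$.
The sets of unit vectors in the definition are closed, so they leave an open arc of the circle free.

\section{The Steering Step}\label{S5}

\subsection{Statement}
The circle acts freely and isometrically on $\cM_n$ by $P\mapsto\ee^{\ii\theta}P$, and this multiplies $Q_q$ by $\ee^{\ii\theta}$.
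We call a tangent vector, or a geodesic, {\em horizontal} if it is orthogonal to the orbits.

\begin{definition}
Let $\cF$ be an admissible family of outgoing packets. Let $q\in\cM_n$, $0<\delta\le1$ and $T\ge2\max(1,\max_jt_j)$.
A smooth function $\phi(T)$ is {\em $(\cF,q,\delta)$-prepared at time $T$} if, for some choice of the constants in the $\Theta_j$,
\[
T\|\zeta(T)\|+\big\|\min(\jx,T)^{3/4}(u(T)-Q_q)\big\|\le\delta\;.
\]
\end{definition}

For such data $\|\phi\|\le\sqrt{8\pi n}+2$ and $\|\psi\|\le1$. Both norms are conserved, so Sections \ref{S3} and \ref{S4} apply.

\begin{proposition}\label{Step}
Let $\cF$ be an admissible family of outgoing packets, let $q:[0,1]\to\cM_n$ be a horizontal geodesic, and let $0<\delta\le1$.
For every sufficiently large $K$ there are an admissible family $\cF'\supset\cF$ of outgoing packets, and numbers $\delta'>0$ and $T'\ge2K^7$,
with the following property.

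If $\phi(T)$ is $(\cF',q(1),\delta')$-prepared at a time $T\ge T'$, then the solution exists on $[K,T]$ and is $(\cF,q(0),\delta)$-prepared at time $K$.
Moreover, for $K\le t\le T$, the sum $W$ of the packets of $\cF$ vanishes for $|x|<t$, and
\begin{equation}\label{StepEst}
\big\|\phi(t)-W(t)-Q_{q(\min(K^{-7}t,1))}\big\|_{H^1}+\|W(t)\|_4\le\delta\;.
\end{equation}
\end{proposition}

The proof takes up the rest of this section. We put
\[
Q:=Q_{q(1)}\;,\qquad\epsilon:=K^{-7}\;,\qquad t_0:=K^7\;,\qquad t':=t-t_0\;,\qquad s:=|t'|\;.
\]
The packets of $\cF$ are called {\em old}. Implicit constants may now depend on $\cF$ and on the geodesic, but not on $K$ or $T$.
We define $\cF',\delta',T'$ for each $K$. We then show that all errors tend to zero as $K\to\infty$, along any sequence of solutions satisfying the hypothesis.
The estimates are proved on the part of each interval where the solution exists.
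They keep $u$ close to a soliton, so Lemma \ref{Near} and Theorem \ref{LWP} give existence on the whole interval.

\subsection{Choice of the new packets}
For a unit vector $\omega$ and a Schwartz function $g$, put
\[
G_{\omega,g}(x):=\int_{\mathbb R}|g(x-a\omega)|^2\,\dd a\;,\qquad X(\omega,g):=\tfrac12\Pi_{q(1)}\big(\omega\,G_{\omega,g}\,Q\big)\;.
\]
We will see that $\epsilon X(\omega,g)$ is the effect of one packet on $\Pi_{q(1)}\psi$.

\begin{lemma}\label{Span}
Let $\Omega$ be a non-empty open arc of the unit circle.
There are finitely many pairwise non-parallel $\omega_l\in\Omega\cup(-\Omega)$, and Schwartz functions $g_l$, with
$\sum_lX(\omega_l,g_l)=\xi_{q(1)}(\dot q(1))$.
\end{lemma}
\begin{proof}
Let $\mathsf v\in T_{q(1)}\cM_n$, and let $\dot\rho$ be the derivative of $|Q_q|^2$ in the direction $\mathsf v$.
The function $G=G_{\omega,g}$ depends only on $x\cdot\ii\omega$. So there is a bounded real $H=H(x\cdot\ii\omega)$ with $\partial_+H=\ii\omega G$.
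By (\ref{Tangent}),
\[
\re\langle X(\omega,g),\xi_{q(1)}(\mathsf v)\rangle=-\tfrac14\int H\dot\rho\;.
\]
In particular every $X(\omega,g)$ corresponds to a horizontal vector.

Suppose that this integral vanishes for all $g$ and all $\omega\in\Omega$.
The derivative $H'$ can be the square of any real test function.
So $\dot\rho$ has zero integral over every line with direction in $\Omega$.
Now $\dot\rho$ is a polynomial in $(z,\overline z)$ divided by $S^3$, it is $O(\jx^{-4})$, and $S\approx\jx^{2n}$.
These bounds persist under rotation by an angle with small imaginary part.
Hence the integral over a line at fixed distance from the origin is real-analytic in the angle.
So all line integrals of $\dot\rho$ vanish, and $\dot\rho=0$. By Lemma \ref{Moduli}(ii), $\mathsf v$ is tangent to the orbit.

Thus the $X(\omega,g)$ with $\omega\in\Omega$ span the horizontal space over $\mathbb R$.
Choose a basis among them, and add its negatives, using $X(-\omega,g)=-X(\omega,g)$.
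The convex hull of these vectors contains the origin in its interior.
This remains true after we perturb the directions to make them pairwise non-parallel.
So every horizontal vector is a combination of them with non-negative coefficients. The coefficients can be absorbed into the $g_l$.
\end{proof}

We fix such $\omega_l,g_l$, with $\Omega$ an arc left free by $\cF$, and put $k_l=K\omega_l$.

{\em Linear waves on the soliton.}
Let $A^Q$ be the spatial potential of $Q$. Define $\vartheta_l$ by $\omega_l\cdot(A^Q+\nabla\vartheta_l)=0$, with $\vartheta_l=0$ where $x\cdot\omega_l=0$.
Since $|\nabla^mA^Q|\lesssim\jx^{-1-m}$, all derivatives of $\vartheta_l$ of order at least one are bounded.
Let $\Xi_l$ solve $\partial_t\Xi_l=\ii\D^Q_-\D^Q_+\Xi_l$, in the form
\[
\Xi_l=K^{-4.5}\,\ee^{\ii\vartheta_l+\ii k_l\cdot x-\ii K^2t'}\,\tilde g_l(t',x-2k_lt')\;,\qquad\tilde g_l(0)=g_l\;.
\]
Then
\[
\partial_t\tilde g_l=\ii\big(\nabla+\ii A^Q+\ii\nabla\vartheta_l\big)^2\tilde g_l+\tfrac\ii2|Q|^2\tilde g_l\;,
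\]
with the coefficients evaluated at $y+2k_lt'$. The coefficients and their spatial derivatives are bounded uniformly in $K$.
Commuting the equation with monomials in $y$ and $\nabla$, we see that $\tilde g_l$ and $\partial_t\tilde g_l$ are bounded in Schwartz space for $|t'|\le1$, uniformly in $K$.

Given constants $c_l$ of modulus one, put $\Xi=\sum_lc_l\Xi_l$ and
\[
\phi^\lin:=\D^Q_-\Xi+\ii Q\im\cC(\overline Q\Xi)\;,\qquad\psi^\lin:=\D_-^Q\D_+^Q\Xi\;,\qquad\rho_1:=2\re(\overline Q\phi^\lin)\;.
\]
Since $\D_+^QQ=0$, we have $\rho_1=2\re\partial_-(\overline Q\Xi)$, and so $\frac12\cC\rho_1=\partial_-\re\cC(\overline Q\Xi)$.
By (\ref{Dpm}) it follows that $\D_+^Q\phi^\lin+\frac12\overline{\cC\rho_1}Q=\psi^\lin$.

For any $\varrho,\jmath$ we have
\begin{equation}\label{Expand}
\begin{gathered}
\cL[|Q|^2+\varrho,\jmath]=\cL_Q+\cL'[\varrho,\jmath]+\tfrac\ii4|\cC\varrho|^2\;,\\
\cL'[\varrho,\jmath]f:=-\ii(\re\cC\jmath)f+\tfrac\ii2\cC\varrho\,\D_+^Qf-\tfrac\ii2\D_-^Q\big(\overline{\cC\varrho}f\big)\;.
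\end{gathered}
\end{equation}
Put $\cL_1:=\cL'[\rho_1,\overline Q\psi^\lin]$. Since $\partial_t\Xi=\ii\psi^\lin$, the linearised equations hold exactly:
\begin{equation}\label{LinEq}
\cL_Q\phi^\lin+\cL_1Q=0\;,\qquad\cL_Q\psi^\lin=0\;.
\end{equation}

Let $\nu:=\langle Kt'\rangle^{-3}$, so that $\int\nu\,\dd t\lesssim K^{-1}$.
Both $K^{4.5}\overline Q\Xi_l$ and $K^{2.5}\overline Q\D_-^Q\D_+^Q\Xi_l$ have the form $\ee^{\ii k_l\cdot x}f$,
where $f$ and all its derivatives are $O(\nu)$ in $L^1\cap L^\infty$.
Two integrations by parts give
\begin{equation}\label{Osc}
\cC(\ee^{\ii k_l\cdot x}f)=(\ii k_l)^{-1}\ee^{\ii k_l\cdot x}f+O_{L^\infty}(K^{-2}\nu)\;.
\end{equation}
Therefore $|\nabla^m\cC(\overline Q\Xi)|\lesssim K^{m-5.5}\nu$ and $|\cC(\overline Q\psi^\lin)|\lesssim K^{-3.5}\nu$. It follows that
\begin{equation}\label{L1}
\|\cL_1f\|\lesssim\nu\,\big(K^{-3.5}\|f\|+K^{-4.5}\|\nabla f\|\big)\;.
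\end{equation}

{\em The new packets.}
For each $l$ we define an outgoing and an incoming packet with parameters $K,\omega_l,t_0$.
At $t'=\pm1$, let $\Theta^Q_l$ solve the first equation of (\ref{Theta}) with $\rho=|Q|^2$.
Its derivatives of order at least one are bounded on $B_l^1$.
Choose the profile $Y_l^\pm$ so that, at $t'=\pm1$,
\[
\frac{K^{-3.5}}{t'}\ee^{\ii|x|^2/4t'}\big(\ee^{-\ii\triangle/t'}Y_l^\pm\big)\Big(\frac x{t'}-2k_l\Big)
=\chi\Big(\frac{2(x-2k_lt')}{K^{1/10}}\Big)\ee^{-\ii\Theta_l^Q}\D_-^Q\Xi_l\;.
\]
The profiles are bounded in Schwartz space, uniformly in $K$. We claim that at $t'=\pm1$
\begin{equation}\label{Match}
\|\ee^{\ii\Theta_l^Q}V_l-\D_-^Q\Xi_l\|+\|\ee^{\ii\Theta_l^Q}V_l^1-\D_-^Q\D_+^Q\Xi_l\|\lesssim K^{-9}\;,\qquad
\|\phi^\lin-\D_-^Q\Xi\|\lesssim K^{-8.5}\;.
\end{equation}
Indeed, the cutoffs cost $O(K^{-\infty})$, and the term $\sigma\cN(Z_0)$ costs $O(K^{-9.5})$ in $H^1$.
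For the second norm use (\ref{Conj}) and $\D_-^Q\D_+^Q=\D_+^Q\D_-^Q+|Q|^2$.
On $B_l^1$ we have $|Q|^2+|\cC(\chi_B|Q|^2)|+|\cC|V_l|^2|\lesssim K^{-5.9}$, which suffices.
The last bound holds because $\nu\approx K^{-3}$.

Let $\cF'$ consist of $\cF$ and the new outgoing packets. It is admissible for large $K$.
The same holds for $\cF$ together with the new incoming packets.
Finally, for later use, $|Q|\lesssim\jx^{-3}$ gives for every packet
\begin{equation}\label{Tail}
\|Q\|_{L^2(B_j^{16})}\lesssim K_j^{-2.9}s_j^{-2}\;.
\end{equation}

\subsection{After the collision: $t_0+1\le t\le T$}
Here $u$ and $\zeta$ refer to the family $\cF'$. We take $\delta'\le K^{-20}$, and use the quantities (\ref{mdef}).
Assume, in a continuity argument, that
\[
\int_t^Tm\le K^{-6}\;,\qquad m\le K^{-6}s^{-1/2}\;.
\]
By (\ref{Tail}) and the preparation of the data, $\lambda_j\lesssim K_j^{-2.9}s_j^{-2}+K^{-6}s_j^{-3/4}$. So Lemma \ref{Gron} applies.
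For a new packet, $F_j\lesssim K^{-7.2}s^{-2.4}$. For an old packet $s_j\approx t\ge K^7$, and $F_j\lesssim K^{-4}t^{-2.4}$.
Since $s\le s_j$ for all $j$, admissibility gives
\[
-m'\le\frac m{100s}+C\big(K^{-7.2}s^{-2.4}+K^{-4}t^{-2.4}\big)\;.
\]
By Gronwall's inequality,
\[
m\lesssim\delta'T^{-1}(T/s)^{1/100}+K^{-7.2}s^{-1.4}+K^{-4}t^{-1.4}(t/s)^{1/100}\;.
\]
Hence $\int_t^Tm\lesssim K^{-6.8}$ and $m\lesssim K^{-7.2}s^{-0.9}$. This closes the argument.

By (\ref{Bj}) with $b=1$, the quantity $N$ of Lemma \ref{Rest} is $O(K^{-6.4})$.
The largest contribution is $\int K^{-3.5}s^{-1}\lambda_j\,\dd t$, from the new packets.
Now choose $\delta'$ so small and $T'$ so large, depending on $K$, that $\varpi(d)\le K^{-7}$ in that lemma. We obtain
\begin{equation}\label{PhaseI}
\|u-Q\|\le K^{-6}\;,\qquad\|\zeta\|\lesssim K^{-7.2}\qquad\text{for }t_0+1\le t\le T\;.
\end{equation}

\subsection{The collision: $|t'|\le1$}
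In this subsection $W,\Psi,u,\zeta$ refer to the old packets only. Put
\[
u^\flat:=u-Q-\phi^\lin\;,\qquad\zeta^\flat:=\zeta-\psi^\lin\;,\qquad e_0:=\|u^\flat\|\;,\qquad e_1:=\|\zeta^\flat\|\;.
\]

{\em Matching at $t'=1$.}
By (\ref{PhaseI}) and (\ref{Tail}), at this time
\begin{equation}\label{L1dens}
\big\|\rho-|Q|^2-|W|^2\big\|_1\lesssim K^{-6}\;.
\end{equation}
Also $|\cC|W|^2|\lesssim K^{-7}$ by (\ref{Vpot}).
So (\ref{Theta}) shows that, for each new packet, $\Theta_l-\Theta_l^Q$ is constant on $B_l^1$ up to $O(K^{-6})$.
Let $c_l$ be the value of $\ee^{\ii(\Theta_l-\Theta_l^Q)}$ at the centre of $B_l^1$.
Then (\ref{Match}) and (\ref{PhaseI}) give $e_0\lesssim K^{-6}$ and $e_1\lesssim K^{-7.2}$ at $t'=1$.

{\em Evolution.}
Assume, in a continuity argument, that $e_0+e_1\le K^{-5}$. Then $\phi$ is bounded in $H^1$.
For the old packets $s_j\approx K^7$, $\mu_j\lesssim e_0+K^{-14}$ and $\|\zeta\|\lesssim K^{-2.5}$.
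So (\ref{rj}) gives $r_j\lesssim K^{-9.5}$.

Write $\rho=|Q|^2+\rho_1+\rho_2$ and $J=\overline Q\psi^\lin+J_2$, where
\begin{align*}
\rho_2&=|\phi^\lin|^2+2\re\big(\overline{(Q+\phi^\lin)}u^\flat\big)+|u^\flat|^2+2\re(\overline uW)+|W|^2\;,\\
J_2&=\overline{(\phi^\lin+u^\flat+W)}\,\psi^\lin+\overline\phi\zeta^\flat+\overline u\Psi+\overline W\Psi\;.
\end{align*}
The terms $|W|^2$ and $\overline W\Psi$, and their Cauchy transforms, are $O(K^{-7})$ in $L^\infty$ by Lemma \ref{Free}.
All other terms of $\rho_2$ are $O(K^{-6}+e_0)$ in $L^{4/3}\cap L^2$; here we use $\|u^\flat\|_4^2\lesssim e_0$.
All other terms of $J_2$ are $O(K^{-6}+e_0+e_1)$ in $L^{4/3}$.
Finally $|\cC\rho_1|^2\lesssim K^{-9}$ and $|\cC\rho_2|\lesssim1$.
So (\ref{Expand}) and (\ref{Cauchy}) give
\begin{equation}\label{L2}
\|(\cL-\cL_Q-\cL_1)f\|\lesssim(K^{-6}+e_0+e_1)\,\|f\|_{H^1\cap W^{1,\infty}}\;.
\end{equation}
The last norm is $O(1)$ for $f=Q+\phi^\lin$, and $O(K^{-1.5})$ for $f=\psi^\lin$.
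Together with (\ref{LinEq}) and (\ref{L1}), this yields
\begin{equation}\label{Coll}
\begin{gathered}
\|\cL u^\flat\|\lesssim K^{-6}+e_0+e_1\;,\qquad\|\cL_1\psi^\lin\|\lesssim K^{-6}\nu\;,\\
\|\cL\zeta^\flat+\cL_1\psi^\lin\|\lesssim K^{-1.5}(K^{-6}+e_0+e_1)\;.
\end{gathered}
\end{equation}
Gronwall's inequality gives first $e_0+e_1\lesssim K^{-6}$, and then $e_1\lesssim K^{-7}$. This closes the argument.

{\em The change of velocity.}
Let $\xi\in\cK_{q(1)}$. Then $\cL_Q\xi=0$, so $\|\cL\xi\|\lesssim K^{-3.5}$ by (\ref{L1}) and (\ref{L2}).
By Lemma \ref{Ident}(i) and (\ref{Coll}),
\[
\langle\zeta^\flat,\xi\rangle\big|_{t'=-1}=\int_{-1}^1\langle\cL_1\psi^\lin,\xi\rangle\,\dd t'+o(\epsilon)\;.
\]
The range of $\D_-^Q$ is orthogonal to $\xi$. Therefore
\[
\langle\cL_1\psi^\lin,\xi\rangle=\int\Big(-\ii\,\psi^\lin\re\cC(\overline Q\psi^\lin)+\ii\,\D_+^Q\psi^\lin\;\partial_-\re\cC(\overline Q\Xi)\Big)\overline\xi\,\dd x\;.
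\]
We insert (\ref{Osc}). To leading order, the $l$-th part of $\psi^\lin$ is $-K^2c_l\Xi_l$, and $\D_+^Q$ acts on it as $\ii k_l$.
Terms with a phase $(k_l+k_{l'})\cdot x$, or $(k_l-k_{l'})\cdot x$ with $l\ne l'$, gain a factor $K^{-1}$ on integration by parts,
because the directions are non-parallel.
Each of the two summands leaves $\sum_lK^4|\Xi_l|^2Q\overline\xi/(2\overline{k_l})$. Hence
\[
\langle\cL_1\psi^\lin,\xi\rangle=K^{-6}\sum_l\omega_l\int|\tilde g_l(t',x-2k_lt')|^2\,Q\overline\xi\,\dd x+O(K^{-7}\nu)\;.
\]
Integrate in $t'$ and substitute $a=2Kt'$. By dominated convergence and Lemma \ref{Span},
\[
\epsilon^{-1}\Pi_{q(1)}\zeta^\flat\big|_{t'=-1}\to\sum_lX(\omega_l,g_l)=\xi_{q(1)}(\dot q(1))\;.
\]

{\em Matching at $t'=-1$.}
The bound (\ref{L1dens}) holds again, since $e_0\lesssim K^{-6}$ and $\|\rho_1\|_1\lesssim K^{-6.5}$.
Attach the new incoming packets, choosing the constants so that $\ee^{\ii(\Theta_l-\Theta_l^Q)}=c_l$ at the centres.
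From now on $u,\zeta$ refer to the old packets together with the new incoming ones. By (\ref{Match}), at $t=t_0-1$,
\begin{equation}\label{PhaseII}
\|u-Q\|\lesssim K^{-6}\;,\qquad\|\zeta\|\lesssim\epsilon\;,\qquad\epsilon^{-1}\Pi_{q(1)}\zeta\to\xi_{q(1)}(\dot q(1))\;.
\end{equation}

\subsection{Before the collision: $K\le t\le t_0-1$}
We use (\ref{mdef}) with $t_0-1$ in place of $T$. Assume, in a continuity argument with a large constant $\Lambda$, that
\begin{equation}\label{BootIII}
m(t)\le\Lambda\epsilon(\epsilon t)^{-1/2}+t^{-3/2}\;.
\end{equation}
Then $\int_t^{t_0-1}m\lesssim\Lambda\epsilon s\le\Lambda$. We use (\ref{Tail}) and (\ref{PhaseII}), and take $K$ large depending on $\Lambda$.

For a new packet, $\lambda_j\lesssim K^{-2.9}s^{-2}+K^{-6}$. So $F_j\lesssim K^{-7.2}s^{-2}+K^{-13}s^{-1}$, and $\int F_j\,\dd t=o(\epsilon)$.
For an old packet, $t/2\le s_j\le t\le K^7$. So $\lambda_j\lesssim K^{-6}+\Lambda/t\lesssim\Lambda t^{-6/7}$, and $F_j\le t^{-2.6}$.
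Lemma \ref{Gron} applies, and gives
\[
-m'\le\Big(\frac1{50t}+\frac{CK^{-1.5}}s\Big)m+C\sum_jF_j\;.
\]
The integral of $K^{-1.5}/s$ over the interval tends to zero.
Hence $m\lesssim\epsilon(\epsilon t)^{-1/50}+t^{-1.6}$, with a constant independent of $\Lambda$. This closes the argument.

By (\ref{Bj}) with $b=\frac12$ and the bounds just obtained,
\[
\int_K^{t_0-1}\Big(\sum_jr_j+\|\jx^{-7/4}\cB(J-\overline u\zeta)\|\Big)\dd t\to0\;,\qquad\sup_{K\le t\le t_0-1}\|W\|_\infty\to0\;.
\]
Fix a small $\tau_0>0$. On $I=[\tau_0/\epsilon,t_0-1]$ we have $m=O(\epsilon)$, and $\cL\zeta$ is supported in $|x|\ge K$.
So $\epsilon^{-1}\int_I\|\jx^{-1/2}\cL\zeta\|\,\dd t=O(K^{-1/2})$.
With (\ref{PhaseII}), all hypotheses of Proposition \ref{Slow} hold on $I$.
On $[K,\tau_0/\epsilon]$ we apply Lemma \ref{Rest} at $q(0)$. There $N\lesssim\tau_0^{1/2}+o(1)$ by (\ref{BootIII}), and $d\le\|Q_{q(\tau_0)}-Q_{q(0)}\|+o(1)$.
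Letting $K\to\infty$ and then $\tau_0\to0$, we conclude that
\begin{equation}\label{PhaseIII}
\sup_{K\le t\le t_0-1}\|u(t)-Q_{q(\epsilon t)}\|\to0\;.
\end{equation}

\subsection{Proof of Proposition \ref{Step}}
Let $\tilde u,\tilde\zeta$ be the remainders relative to the old packets only.
The new packets, and also $\phi^\lin$ and $\psi^\lin$, are $O(K^{-2.5})$ in $L^2$.
So the three preceding subsections show that, uniformly on $[K,T]$,
\[
\|\tilde u-Q_{q(\min(\epsilon t,1))}\|+\|\D_+\tilde u\|\to0\;.
\]
The old packets are supported in $|x|\ge t$, and are $O(1/t)$ in $L^\infty$. Now (\ref{StepEst}) follows from Lemma \ref{Near}.

It remains to check the preparation at time $K$. By (\ref{BootIII}),
\[
K\|\tilde\zeta(K)\|\lesssim Km(K)+K^{-1.5}\to0\;.
\]
Let $w=\min(\jx,K)$. Apply (\ref{Weight}) on $[K,t_0-1]$ and use (\ref{PhaseII}). We get
\[
\|w\tilde u(K)\|\lesssim K^{-2.5}+\|\jx Q\|+K^{-5}+\int_K^{t_0-1}m+Km(K)\lesssim1\;.
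\]
By H\"older's inequality and (\ref{PhaseIII}), $\|w^{3/4}(\tilde u(K)-Q_{q(0)})\|\lesssim\|\tilde u(K)-Q_{q(0)}\|^{1/4}\to0$.
This proves the proposition. \qed

\section{Completion of the Proof of the Main Theorem}\label{S6}

We first check that prepared data exist.

\begin{lemma}\label{Data}
Given $\cF$, $q\in\cM_n$ and $\delta>0$, there is an $(\cF,q,\delta)$-prepared function at every sufficiently large time $T$.
\end{lemma}
\begin{proof}
Put $Q^T:=\chi(4x/T)Q_q$, and take
\[
\phi(T):=\ee^{\ii\Theta_0}Q^T+\sum_j\ee^{\ii\Theta_j}V_j(T)\;.
\]
The summands have disjoint supports, so $\rho$ does not depend on the phases.
Define $\Theta_j$ by the first equation of (\ref{Theta}).
Define $\Theta_0$ in $|x|<T$ by $\partial_+\Theta_0=\frac\ii2\overline{\cC\sum_j|V_j|^2}$ and $\Theta_0(0)=0$.
Then $u=\ee^{\ii\Theta_0}Q^T$, and
\[
\zeta=\ee^{\ii\Theta_0}\big(\partial_++\tfrac12\overline{\cC|Q^T|^2}\big)Q^T=O_{L^2}(T^{-3})\;.
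\]
Since $|\Theta_0|\lesssim|x|/T$ on the support of $Q^T$, we also have $\|\jx^{3/4}(u-Q_q)\|\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Take $\delta_0=\min(c_0,\delta(0)/2)$ in the definition of admissibility, and let $C_0$ be a large absolute constant.

The quotient of $\cM_n$ by the circle is a Riemannian manifold.
Nearby points in it are joined by short geodesics, and these lift to horizontal geodesics.
So there are $0=\alpha_0<\alpha_1<\cdots\to\infty$ and horizontal geodesics $q_k:[0,1]\to\cM_n$, with $q_{k+1}(0)=q_k(1)$, such that
\begin{equation}\label{Broken}
\inf_\theta\|Q_{q_k(\tau)}-\ee^{\ii\theta}Q_{\gamma(a)}\|_{H^1}\le\delta_k:=\delta(\alpha_k)/C_0
\qquad\text{for }\tau\in[0,1],\ a\in[\alpha_{k-1},\alpha_k]\;.
\end{equation}

Let $\cF_0$ be empty, $\delta_0'=1$ and $T_0'=2$.
For $k\ge1$, apply Proposition \ref{Step} to $\cF_{k-1}$, $q_k$ and $\min(\delta_k,\delta'_{k-1})$, with some $K=K_k\ge T'_{k-1}$.
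This produces $\cF_k$, $\delta_k'$ and $T_k'$.
By Lemma \ref{Data} there is a smooth solution $\phi_k$ which is $(\cF_k,q_k(1),\delta_k')$-prepared at some time $T\ge T_k'$.

We apply Proposition \ref{Step} to $\phi_k$ repeatedly.
The solution exists back to time $K_1$, and for $1\le j<k$ it is $(\cF_j,q_j(1),\delta_j')$-prepared at time $K_{j+1}\ge T_j'$.
Hence, for $j<k$ and $K_j\le t\le K_{j+1}$, the difference $w_k:=\phi_k(t)-Q_{q_j(\min(K_j^{-7}t,1))}$ satisfies
\begin{equation}\label{wk}
\|w_k\|_{H^1}\le\delta_0+\delta_j\;,\qquad\|w_k\|_{H^1(|x|<t)}+\|w_k\|_4\lesssim\delta_j\;,
\end{equation}
with an absolute constant.

On each compact time interval, $\phi_k$ is therefore bounded in $H^1$, and $\partial_t\phi_k$ is bounded in $H^{-1}$.
A subsequence converges to some $\phi$ in $C_tL^p_{\mathrm{loc}}$ for all $p<\infty$, and weakly in $H^1$ at each time.
Then $\cC\rho_k\to\cC\rho$ locally uniformly, because the mass in $|y|\ge L$ contributes $O(1/L)$.
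Also $\psi_k\rightharpoonup\psi$ in $L^2$ and $J_k\rightharpoonup J$ in $L^{4/3}$, so $\cC J_k\rightharpoonup\cC J$ in $L^4$.
Thus $\phi\in L^\infty_{\mathrm{loc}}([K_1,\infty),H^1)$ solves (\ref{CSS}).
By Theorem \ref{LWP}, $\phi\in C([K_1,\infty),H^1)$. The bounds (\ref{wk}) pass to the weak limit.

Translate time so that $K_1$ becomes $0$. Let $\alpha$ map $[K_j-K_1,K_{j+1}-K_1]$ affinely onto $[\alpha_{j-1},\alpha_j]$.
Then (\ref{Broken}) and (\ref{wk}) give (\ref{MainEst}), if $C_0$ is large enough.
Multiplying $\phi$ by a constant phase makes $\theta(0)=0$. \qed

\subsection{Proof of Corollary \ref{Cor}}
For (i), we use that $\cM_n$ is connected.
Choose a path $\gamma$ which starts at $q$ and visits each point of a countable dense set at arbitrarily late times.
Take $\delta(0)$ small and $\delta(a)\to0$. Theorem \ref{Main} gives the first assertion.

Suppose that (\ref{Resol}) holds, and let $|\phi(t_m)|\to|Q_{q'}|$ in $L^2_{\mathrm{loc}}$.
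By the decoupling condition, products of distinct terms in the sum tend to zero in $L^1$.
So the sum of the $N$ densities tends to $|Q_{q'}|^2$ in $L^1_{\mathrm{loc}}$.
Along a subsequence, each density converges vaguely to zero, to a point mass,
or to a translated, rotated and rescaled copy of $|Q^j|^2$.
The last case occurs for at most one $j$, and point masses cannot occur.
Hence $|Q_{q'}|$ is such a copy of some $|Q^j|$.
By Lemma \ref{Moduli}(ii), $\cM_n$ is then covered by at most $N$ orbits of the five-dimensional group $f(z)\mapsto\ee^{\ii\theta}f(az+b)$.
This is impossible, since $\cM_n$ has real dimension $4n-2\ge6$.

For (ii), let $\lambda_j=(2+a)^{-j}$ for $a\ge0$, and put
\[
f_a(z):=\frac{\lambda_1^2}{z^2}\prod_{j=1}^{N-1}\Big(1+\frac{\lambda_j^2\lambda_{j+1}^2}{z^4}\Big)^{(-1)^j}\;.
\]
This rational function has degree $2N$ and is $O(z^{-2})$ at infinity. So $f_a=P/R$ defines a continuous path $\gamma(a)$ in $\cM_{2N}$.
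As $a\to\infty$, $f_a(\lambda_jz)$ tends to $z^{-2}$ for odd $j$ and to $z^2$ for even $j$, locally uniformly on $\mathbb C\setminus\{0\}$.
Now $|Q_\gamma|^2=8|f'|^2/(1+|f|^2)^2$.
So at each scale $\lambda_j$ the density converges to $32|x|^2/(1+|x|^4)^2$, which has mass $16\pi$.
These $N$ contributions exhaust the total mass $16\pi N$.
Hence $|Q_{\gamma(a)}|^2$ minus the sum in (ii) tends to zero in $L^1$.
Apply Theorem \ref{Main} with $\delta(a)\to0$. \qed

\begin{remark}
Between two consecutive scales of this tower, $Q_{\gamma(a)}$ has four simple zeros on a circle.
They restore the winding number that the next bubble needs.
An equivariant function cannot have such zeros, which is why these towers are absent in \cite{KKO2}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AC} Y. Aharonov, A. Casher:
{\em Ground state of a spin-$1/2$ charged particle in a two-dimensional magnetic field}.
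Phys. Rev. A {\bf 19} (1979), 2461--2462.

\bibitem{ALN} A. Ataei, D. Lundholm, D.-T. Nguyen:
{\em A generalized Liouville equation and magnetic stability}. arXiv:2404.09332.

\bibitem{AHK} S. Avramska-Lukarska, D. Hundertmark, H. Kova\v{r}\'{\i}k:
{\em Absence of positive eigenvalues of magnetic Schr\"odinger operators}. arXiv:2003.07294.

\bibitem{BW} M. Ballesteros, R. Weder:
{\em High-velocity estimates for the scattering operator and Aharonov-Bohm effect in three dimensions}. arXiv:0711.2569.

\bibitem{BBS} L. Berg\'e, A. de Bouard, J.-C. Saut:
{\em Blowing up time-dependent solutions of the planar, Chern-Simons gauged nonlinear Schr\"odinger equation}.
Nonlinearity {\bf 8} (1995), 235--253.

\bibitem{CHS1} X. Chen, J. Holmer, S. Shen:
{\em Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation}. arXiv:2611.17243.

\bibitem{CHS2} X. Chen, J. Holmer, S. Shen:
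{\em A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}. arXiv:2611.17291.

\bibitem{CHS3} X. Chen, J. Holmer, S. Shen:
{\em Conformal oscillation, a global Kelvin tower, and concentric Type II blow-up for the three-dimensional quintic wave equation}. arXiv:2611.41699.

\bibitem{EM} M. Engelstein, D. Mendelson:
{\em Non-uniqueness of bubbling for wave maps}. arXiv:2005.14128.

\bibitem{EW} V. Enss, R. Weder:
{\em The geometrical approach to multidimensional inverse scattering}.
J. Math. Phys. {\bf 36} (1995), 3902--3921.

\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai:
{\em Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau-Lifshitz, and Schr\"odinger maps on $\mathbb R^2$}.
Commun. Math. Phys. {\bf 300} (2010), 205--242.

\bibitem{Huh} H. Huh:
{\em Energy solution to the Chern-Simons-Schr\"odinger equations}.
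Abstr. Appl. Anal. 2013, Article ID 590653.

\bibitem{JP} R. Jackiw, S.-Y. Pi:
{\em Classical and quantal nonrelativistic Chern-Simons theory}.
Phys. Rev. D {\bf 42} (1990), 3500--3513.

\bibitem{KK} K. Kim, S. Kwon:
{\em Construction of blow-up manifolds to the equivariant self-dual Chern-Simons-Schr\"odinger equation}.
Ann. PDE {\bf 9} (2023).

\bibitem{KKO1} K. Kim, S. Kwon, S.-J. Oh:
{\em Blow-up dynamics for smooth finite energy radial data solutions to the self-dual Chern-Simons-Schr\"odinger equation}. arXiv:2010.03252.

\bibitem{KKO2} K. Kim, S. Kwon, S.-J. Oh:
{\em Soliton resolution for equivariant self-dual Chern-Simons-Schr\"odinger equation in weighted Sobolev class}. arXiv:2202.07314.

\bibitem{Lim} Z. M. Lim:
{\em Large data well-posedness in the energy space of the Chern-Simons-Schr\"odinger system}.
J. Differential Equations {\bf 264} (2018), 2553--2597. arXiv:1512.06605.

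\bibitem{LS} B. Liu, P. Smith:
{\em Global wellposedness of the equivariant Chern-Simons-Schr\"odinger equation}.
Rev. Mat. Iberoam. {\bf 32} (2016), 751--794.

\bibitem{LST} B. Liu, P. Smith, D. Tataru:
{\em Local wellposedness of Chern-Simons-Schr\"odinger}.
Internat. Math. Res. Notices 2014, no. 23, 6341--6398.

\bibitem{Man} N. S. Manton:
{\em A remark on the scattering of BPS monopoles}.
Phys. Lett. B {\bf 110} (1982), 54--56.

\bibitem{Mer} F. Merle:
{\em Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}.
Commun. Math. Phys. {\bf 129} (1990), 223--240.

\bibitem{OP} S.-J. Oh, F. Pusateri:
{\em Decay and scattering for the Chern-Simons-Schr\"odinger equations}.
Internat. Math. Res. Notices 2015, Article ID rnv093.

\bibitem{Shape}
{\em Shape oscillations and fixed-profile decompositions for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation}.
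Preprint, arXiv:2612.50874.

\bibitem{Spe} J. M. Speight:
{\em The adiabatic limit of wave map flow on a two torus}. arXiv:1207.4367.

\bibitem{Stu} D. Stuart:
{\em Dynamics of abelian Higgs vortices in the near Bogomolny regime}.
Commun. Math. Phys. {\bf 159} (1994), 51--91.

\bibitem{Top} P. Topping:
{\em Winding behaviour of finite-time singularities of the harmonic map heat flow}.
Math. Z. {\bf 247} (2004), 279--302.

\bibitem{Ward} R. S. Ward:
{\em Slowly-moving lumps in the $\mathbb{CP}^1$ model in $(2+1)$ dimensions}.
Phys. Lett. B {\bf 158} (1985), 424--428.

\end{thebibliography}
\end{document}
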